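# Dense Error Correction for Low-Rank Matrices without Random Signs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a low-rank matrix after most of its entries, at unknown locations, have been overwritten by those of an arbitrary unrelated matrix. Principal Component Pursuit tolerates any fixed fraction $\rho<1$ of errors with random signs, but overwriting defeats it once $\rho>1/2$. We show that exact recovery remains possible for every $\rho<1$. For an $n\times n$ matrix with Gaussian factors and rank up to $n/\mathrm{polylog}(n)$, an efficient algorithm outputs at most $1/(1-\rho)$ matrices, one of which is the original. This list size is optimal. In particular, the algorithm solves mixture matrix completion at nearly linear rank: it separates any fixed number of low-rank matrices from an unlabelled mixture of their entries.

## I. Introduction

Many data matrices are close to low rank, and many contain gross errors. The standard convex method for recovering a low-rank matrix $L_0$ from $D=L_0+S_0$ is Principal Component Pursuit (PCP) [2], [3]:
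$$\min_{L,S}\ \|L\|_*+\lambda\|S\|_1\quad\text{s.t.}\quad D=L+S.$$
Ganesh, Wright, Li, Candès and Ma [1] showed that $S_0$ need not be sparse. Their result can be stated informally as follows.

> *For any fixed $\rho<1$, PCP recovers an incoherent matrix of rank $O(n/\log^2n)$ from errors on a random fraction $\rho$ of its entries, if the error signs are independent and unbiased.*

The sign hypothesis makes the errors cancel, so that the true value is a median of each observed entry. An occlusion does not behave this way. It replaces an entry by a value from some other source, and that source may be highly structured. It may even be another low-rank matrix with the same distribution as $L_0$. Once most entries are replaced, neither the mean nor the median of an entry points to $L_0$, and several low-rank matrices may explain the data equally well.

The appropriate goal is then *list decoding*: produce a short list that contains $L_0$ exactly. We prove that this can be done efficiently for every $\rho<1$, with the shortest possible list, at ranks within a polylogarithmic factor of $n$. The occluding matrix is only required to be independent of $L_0$ and of the error locations.

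## II. Assumptions and Main Result

**Assumption A: Gaussian factors for $L_0$.** We take $L_0=U\Sigma V^*$, where $U,V\in\mathbb R^{n\times r}$ have independent $\mathcal N(0,1)$ entries. The diagonal matrix $\Sigma$ is fixed and unknown. It is normalized by $\|\Sigma\|_F=1$, and its diagonal entries lie in $[1/(\chi\sqrt r),\,\chi/\sqrt r]$ for a constant $\chi\ge1$. Up to scale, $\chi=1$ is the model simulated in [1].

**Assumption B: Random support and arbitrary occluder.** Each entry belongs to $\Omega$ independently with probability $\rho$, independently of $L_0$. Let $\Lambda=\Omega^c$ be the set of *clean* entries, and let $\kappa=1-\rho$. We observe
$$D_{ij}=\begin{cases}(L_0)_{ij},&(i,j)\in\Lambda,\\ M_{ij},&(i,j)\in\Omega,\end{cases}$$
where $M$ is an arbitrary fixed real matrix. Both $M$ and $\Omega$ are unknown. By conditioning, $M$ may also be random and independent of $(L_0,\Omega)$.

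We work in exact real arithmetic and, as in [1], [2], take convex programs to be solved exactly. An algorithm is *efficient* if it uses polynomially many arithmetic operations, elementary function evaluations, singular value decompositions and convex programs, all of polynomial size. "With high probability" (w.h.p.) means with probability tending to one as $n\to\infty$, uniformly in $r$, $\Sigma$ and $M$.

**Theorem 1 (Dense error correction without random signs).** *Fix $\rho<1$ and $\chi\ge1$. Suppose that Assumptions A and B hold and that*
$$1\le r\le n/\log^{C_0}n,$$
*where $C_0$ is a numerical constant. There is an efficient randomized algorithm that, given $D,r,\rho,\chi$, outputs a list of at most $1/(1-\rho)$ matrices which with high probability contains $L_0$.*

The proof gives $C_0=250$, which we have not optimized. The exponents in the rank bound and in the operation count do not depend on $\rho$.

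**Relations to Existing Results.** The guarantees for PCP beyond $\rho=1/2$ assume random signs [1], [4]. Results on approximate recovery under oblivious outliers likewise use symmetric noise [5]. Those results allow deterministic $L_0$, and their additive error model differs from ours, so neither kind of theorem contains the other.

Pimentel-Alarcón [6] introduced mixture matrix completion, gave identifiability conditions and proposed an alternating heuristic. Chen, Ma, Poor and Chen [7] gave a provable algorithm for mixtures of low-rank matrices observed through Gaussian measurements rather than entries. Approximation schemes for $\ell_0$ low-rank approximation are polynomial only for bounded rank [8]. To our knowledge, no efficient exact algorithm was known under Assumption B for $\rho>1/2$ and polynomially growing rank.

List-decodable estimation was developed in [9], and for linear regression in [10], [11]. In regression the design matrix is given, whereas here both factors are unknown.

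Our proof borrows several ideas:

- Weighted second moments are used to find hidden directions in [12], [13].
- The program (2) is in the spirit of weak regularity [14] and of the maximum-entropy selection in [10], [11].
- Step 3 begins with a Nyström extension [15].
- Step 4 adapts the alternating methods of [16], [17].

## III. Main Ideas of the Proof

We write $\|\cdot\|$ for the spectral or Euclidean norm, $\circ$ for the entrywise product, and $u_i,v_j$ for the rows of $U,V$. Scalar functions of matrices act entrywise, and sets of entries are identified with their indicator matrices. The constants $c,C$ depend only on $\rho$ and $\chi$.

The first lemma shows that it suffices to find the row space of $L_0$ on a small set of columns. Call a random set $J\subset[n-1]$ *admissible* if:

- $(J,\Lambda)$ is independent of $(U,V)$;
- $|J|\ge(\log n)^{4/3}$ and $r=o(|J|)$;
- w.h.p. every row has at least $\kappa|J|/2$ clean entries in $J$.

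**Lemma 1 (Extension and pruning).** *Suppose that polynomially many pairs $(J',\mathcal S)$, with $\mathcal S$ a subspace of $\mathbb R^{J'}$, are computed without reading the last column of $D$. Suppose that w.h.p. one of them is $(J,\operatorname{range}V_J)$, with $J$ admissible. Then a list as in Theorem 1 can be computed efficiently. If $r\le(\log n)^{1/3}$, such pairs can themselves be computed efficiently.*

From now on let $r>(\log n)^{1/3}$, and set
$$m=\min(\lfloor n/3\rfloor,r^4),\quad \ell=\log m,\quad \sigma=m/\sqrt r,\quad \delta=\ell^{-30},\quad\varepsilon=\ell^{-5}.$$
For large $n$,
$$m\ge(\log n)^{4/3},\qquad m^{1/4}\le r\le4m\ell^{-250}.\tag{1}$$

We use only the leading $2m\times2m$ block of $D$. For each $i\le m$, swap rows $i$ and $m+i$ with probability $1/2$, and do the same for columns, all independently. Conditional on the swaps, Assumptions A and B still hold.

Split the block into four $m\times m$ blocks, so that $L_{ab}=U_a\Sigma V_b^*$ for $a,b\in\{1,2\}$. The nonzero singular values of each $L_{ab}$ are of order $\sigma$. For an $m\times m$ matrix $X$, let $\operatorname{av}[X]$ be its average entry. Put $\langle X,Y\rangle=\operatorname{av}[X\circ Y]$ and $\|X\|_{\rm av}=\|X\|_F/m$.

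The algorithm learns from block $11$ and then recovers block $22$.

**Step 1: A space that nearly contains $L_{11}$.** Let $F$ be $D$ with its entries clipped to $[-\ell,\ell]$. Let $P,Q$ project onto the left and right singular vectors of $F_{11}$ with singular values above $\delta\sigma$. Let $F^+$ be the pseudoinverse of $PF_{11}Q$, and define
$$\mathcal V=\{X:X=PXQ\},\qquad\Phi=F_{21}F^+,\qquad\Psi=(F^+F_{12})^*.$$

**Lemma 2.** *There are matrices $W_1,W_2$, each with at most $2r\ell^{122}$ orthonormal columns and determined by $M$ and the swaps, with the following property. Let $\mathcal V^+$ be the space of matrices with columns in $\operatorname{range}[U_1\ W_1]$ and rows in $\operatorname{range}[V_1\ W_2]$. Then w.h.p.:*

*(a) every $X\in\mathcal V$ satisfies $\|X-\mathcal P_{\mathcal V^+}X\|_{\rm av}\le4\delta\|X\|_{\rm av}$;*

*(b) $\|L_{11}-\mathcal P_{\mathcal V}L_{11}\|_{\rm av}\le C\delta$;*

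*(c) $\|\Phi\|,\|\Psi\|\le2$ and $\|\Phi L_{11}\Psi^*-L_{22}\|_{\rm av}\le C\delta$.*

**Step 2: Reduction to constant dimension.** The space $\mathcal V$ mixes the signal with the occluder and is too large to search. Put $G=(1+\cos D_{11})/2$. For a matrix $R$, define the self-adjoint operator
$$\mathcal A_R(X)=\mathcal P_{\mathcal V}(R\circ\mathcal P_{\mathcal V}X).$$

We shall see that $L_{11}$ is an approximate eigenvector of $\mathcal A_G$. However, the occluder may create many other eigenvectors with the same eigenvalue. To remove them we solve the convex program
$$\min_{h\ge0,\ \operatorname{av}[h]=\operatorname{av}[G]}\ \operatorname{av}[h\log h]+\tfrac12\big\|(\mathcal A_{h-G}-\eta I)_+\big\|_{HS}^2,\qquad\eta=\kappa/10.\tag{2}$$
Here $h$ is an $m\times m$ matrix, and $(\cdot)_+$ is the positive part of an operator. Let $\Theta=(\mathcal A_{h-G}-\eta I)_+$ at the optimum. Let $\mathcal E$ be the span of the eigenvectors of $\Theta$ with eigenvalue at least $\kappa/20$.

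The optimal $h$ cancels all but boundedly many large eigenvalues. It cannot cancel the signal, because of the following integration-by-parts formulas.

**Lemma 3.** *Write $L=L_{11}$ and $c_0=\kappa/(2\sqrt e)$. W.h.p., for all $X,X'\in\mathcal V$ with $\|X\|_{\rm av}\le\ell$ and $\|X'\|_{\rm av}\le1$:*

*(a) $\operatorname{av}[L\circ X'\circ e^{\mathrm iX}]=\langle L,X'\rangle\operatorname{av}[e^{\mathrm iX}]+\mathrm i\langle L,X\rangle\operatorname{av}[X'\circ e^{\mathrm iX}]+O(\ell^{-14})$;*

*(b) $\langle G\circ L,X'\rangle=(\operatorname{av}[G]-c_0)\langle L,X'\rangle+O(\ell^{-14})$.*

**Lemma 4.** *W.h.p., $\dim\mathcal E\le80/\kappa^2$ and $\|L_{11}-\mathcal P_{\mathcal E}L_{11}\|_{\rm av}\le C\ell^{-7}$.*

**Step 3: An estimate in spectral norm.** A small relative error in Frobenius norm can still miss entire singular directions. We therefore improve the estimate on the fresh block $22$.

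Let $Y$ run over an $\varepsilon$-net of the $\|\cdot\|_{\rm av}$-unit sphere of $\mathcal E$, and cap the singular values of $Y$ at $4\chi\sigma$. Let $s$ run over the multiples of $1/m$ in $[1/2,2]$. For large $m$ there are at most $m^2$ pairs $(Y,s)$. For each pair, form
$$\hat Y=s\,\Phi Y\Psi^*,\qquad Z=\kappa^{-1}\cos\big(\ell(D_{22}-\hat Y)\big)\circ F_{22}.$$
For the right pair, the cosine is close to one on most clean entries. On occluded entries it oscillates rapidly, which destroys the structure of $M$.

**Lemma 5.** *W.h.p., one of these matrices satisfies $\|Z-L_{22}\|\le\ell^{-2}\sigma$.*

**Step 4: Exact recovery of a block.** From such an estimate, a local iteration identifies every clean entry of the block.

**Lemma 6.** *There is an efficient procedure that, w.h.p., returns $L_{22}$ from $D_{22}$ and any $Z$ with $\|Z-L_{22}\|\le\ell^{-2}\sigma$.*

*Proof of Theorem 1.* Small ranks are covered by Lemma 1. Otherwise, apply Lemma 6 to every $Z$ from Step 3 and record the row space of each output, dropping runs that fail. The columns of block $22$ are admissible by (1) and Chernoff's bound. Lemma 1 now applies. ∎

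## IV. Consequences and Limits

**Corollary 1 (Mixture matrix completion).** *Fix $K\ge1$ and $0<\kappa\le1/K$. Let $L^{(1)},\dots,L^{(K)}$ be independent and obey Assumption A with a common rank $r\le n/\log^{C_0}n$. Suppose that each entry independently shows the value of $L^{(k)}$ with probability $\kappa$, for each $k$, and is otherwise missing. No labels are given. With missing entries set to zero, the algorithm of Theorem 1 w.h.p. outputs exactly $\{L^{(1)},\dots,L^{(K)}\}$.*

*Proof.* Fix $k$. Generate $M$ using fresh labels conditioned to differ from $k$. Then Assumption B holds with $L_0=L^{(k)}$, so $L^{(k)}$ is in the list.

Conversely, the proof of Lemma 1 shows that a listed matrix has no zero entry and agrees with the last column of $D$ in at least $\kappa n/2$ places. At least $r$ of these come from a single $L^{(k)}$. Statement (4) in that proof then identifies the matrix with $L^{(k)}$. ∎

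If the ranks and weights differ, running the algorithm with the parameters of a given component still yields a list containing that component.

*The list size is optimal.* Take $K=\lfloor1/\kappa\rfloor$ above. Any algorithm with the recovery guarantee of Theorem 1 must list all $K$ components.

*PCP fails under Assumption B.* Take $M=0$ and $\rho>1/2$. Then w.h.p. $\|\Lambda\circ L_0\|_1<\|\Omega\circ L_0\|_1$. Hence $L=0$ has a smaller objective than $L_0$, for every $\lambda$.

*The occluder cannot depend arbitrarily on $L_0$.* For $\rho\ge1/2$, choose $M_{ij}=\pm(L_0)_{ij}$ at random, so that each entry of $D$ is that of $L_0$ times an independent fair sign. All $2^n$ matrices obtained by changing the signs of rows of $L_0$ are then equally likely given $D$.

## V. Discussion

Dense error correction does not require the errors to cancel. For a matrix with Gaussian factors, it is enough that the overwriting values are unrelated to the matrix. The only ambiguity that remains is the unavoidable one, among at most $1/(1-\rho)$ explanations.

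The theorem is asymptotic. Its logarithmic factors put it far from practical sizes, and we report no simulations. It remains open to reach rank proportional to $n$, to remove the bound on the condition number, and to prove stability under small noise on the clean entries.

## Appendix: Proofs of the Lemmas

Besides standard concentration inequalities [18], we use the following facts.

**(F1)** The singular values of a standard Gaussian $m\times r$ matrix $V$ lie in $\sqrt m\pm(\sqrt r+t)$ with probability at least $1-2e^{-t^2/2}$. By a union bound, w.h.p. $\|V_J\|^2\le C(r+|J|\log(em/|J|))$ for all $J$. Integrating over level sets gives, for all $t\in\mathbb R^m$,
$$\|\operatorname{diag}(t)V\|^2\le C\big(r\|t\|_\infty^2+\ell\|t\|^2\big).$$

**(F2)** If an $m\times m$ matrix $A$ has independent rows $A_i$, then $\mathbb E\|A\|^2\le C(\|\mathbb EA^*A\|+\ell\,\mathbb E\max_i\|A_i\|^2)$ [19].

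**(F3)** If $u$ is standard Gaussian and $\varphi:\mathbb R^r\to\mathbb R^r$ is smooth with bounded derivatives, then $\mathbb E(u^*\varphi-\operatorname{div}\varphi)^2\le\mathbb E\|\varphi\|^2+\mathbb E\|\nabla\varphi\|_F^2$ [20, Sec. 1.3].

**(F4)** If $v$ is standard Gaussian and $g$ is affine in $v$, direct computation gives $\operatorname{Var}(v^*\Sigma g)\le2\|\Sigma\|^2\mathbb E\|g\|^2\le(C/r)\,\mathbb E\|g\|^2$.

By (1), w.h.p. the $2m\times2m$ block satisfies $|(L_0)_{ij}|\le\ell$ and $\|\Sigma u_i\|,\|\Sigma v_j\|=1+o(1)$ for all $i,j$. Let $\bar M$ be $M$ clipped to $[-\ell,\ell]$, and put $N=\rho\bar M$. On that event,
$$F=\kappa L_0+N+E,\qquad E=(\Lambda-\kappa)\circ(L_0-\bar M).\tag{3}$$
Given $L_0$, the entries of $E$ are independent, centered and bounded by $2\ell$. Hence w.h.p. $\|E\|\le C\ell\sqrt m\le\delta^2\sigma$.

### Proof of Lemma 1

*Genericity.* Almost surely, the following holds, as does its analogue for rows.

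$(*)$ *A nonzero $x\in\operatorname{range}U$ that agrees with column $j$ of $D$ on a set $I$ of $r+1$ rows is column $j$ of $L_0$, and those $r+1$ entries are clean.*

Any $r$ rows of $U$ are linearly independent, so the claim is clear if all the entries are clean. Otherwise let $I'\subset I$ index the occluded ones, and let $\lambda$ span the left kernel of $U_I$. All coordinates of $\lambda$ are nonzero, and agreement forces
$$\sum_{i\in I'}\l_{\phantom{}}\!\!\!\lambda_i\,(M_{ij}-u_i^*\Sigma v_j)=0 .$$
If $I'\ne I$, then $\sum_{i\in I'}\lambda_iu_i\ne0$, so this event has probability zero over $v_j$. If $I'=I$, it says that the fixed vector $M_{I,j}$ lies in a uniformly random hyperplane. That has probability zero unless $M_{I,j}=0$, which forces $x=0$.

*Decoding one row.* Given an $r$-dimensional subspace $\mathcal S\subset\mathbb R^q$ and $y\in\mathbb R^q$, solve
$$\min_{x\in\mathcal S}\ \|y-x\|_1-\mu\operatorname{sgn}(y)^*x$$
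for each multiple $\mu$ of $1/q$ in $[-q,q]$. Return the first nonzero solution that agrees with $y$ in $r+1$ places.

Let $J$ be admissible and $q=|J|$. Take $\mathcal S=\operatorname{range}V_J$, $y=D_{i,J}$ and $x_0=V_J\Sigma u_i$. Condition on $J,\Lambda,u_i$, and assume that $y$ has at least $\kappa q/2$ clean entries. Outside an event of probability $e^{-cq}$,
$$\|w_\Lambda\|_1\ge c\sqrt q\,\|w\|\ \ \text{for all }w\in\mathcal S,\qquad\operatorname{sgn}(y)^*x_0\ge c\sqrt q\,\|x_0\|.$$
The first bound is the usual $\ell_1$ lower bound for a tall Gaussian matrix. The second follows because the occluded coordinates contribute a centered Gaussian of variance at most $q\|\Sigma u_i\|^2$.

Put $z_\mu=\Omega_{i,J}\circ\operatorname{sgn}(x_0-y)-\mu\operatorname{sgn}(y)$. By the second bound, some grid value with $|\mu|\le C$ has $|z_\mu^*x_0|\le\|x_0\|$. Given $x_0$, the space $\mathcal S\cap x_0^\perp$ is uniformly distributed and has dimension $o(q)$. So for any fixed $c'>0$ we have $\|\mathcal P_{\mathcal S}z_\mu\|\le c'\sqrt q$, except with probability exponentially small in $q$.

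Moving from $x_0$ to $x_0+w$ increases the objective by at least $\|w_\Lambda\|_1+z_\mu^*w$. This is positive for nonzero $w\in\mathcal S$, so $x_0$ is the unique solution for this $\mu$. By $(*)$, no other vector is returned. Since $q\ge(\log n)^{4/3}$, w.h.p. all $n$ rows are decoded correctly. The same argument decodes all columns from $\operatorname{range}U$.

*Candidates.* For each input pair, decode every row and let $\mathcal U\subset\mathbb R^n$ be the column space of the result. Then decode every column of $D$ in $\mathcal U$, obtaining a matrix $X$. Keep $X$ only if:

- all decodings succeed and $\dim\mathcal U=r$;
- $X$ has no zero entry;
- $X$ agrees with $D$ in at least $\kappa n-n^{2/3}$ places in every row and column.

W.h.p. $L_0$ is kept.

*Pruning.* Let $A(X)=\{i:X_{in}=D_{in}\}$. Almost surely $A(L_0)$ is the clean set of the last column. We claim that w.h.p. every kept $X$ satisfies
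$$|A(X)\cap A(L_0)|\ge r\quad\Longrightarrow\quad X=L_0.\tag{4}$$

Condition on everything except $v_n$ and the last column of $\Lambda$. This fixes the spaces $\mathcal U$. Let $I$ be a set of $r$ rows. If the restriction of $\mathcal U$ to $I$ is a proper subspace of $\mathbb R^I$, it almost surely misses $U_I\Sigma v_n$. Otherwise $\mathcal U$ has a unique basis matrix $U^I$ that equals $U$ on $I$. Let $C_I$ be the set of all rows on which $U^I$ and $U$ agree.

Suppose that $I\subset A(X)\cap A(L_0)$. Then the last column of $X$ is $U^I\Sigma v_n$. A nonzero linear form in $v_n$ almost surely avoids any given value. Since there are finitely many $I$ and $X$ has no zero entry, almost surely $A(X)\subset C_I\cap A(L_0)$.

For a given $\mathcal U$, two sets $C_I$ that share $r$ rows coincide. As $r=o(n)$, only $O(1)$ of these sets have size at least $\kappa n/2$. By Hoeffding's inequality and a union bound, w.h.p. all such sets satisfy $|C_I\cap A(L_0)|\le\kappa|C_I|+n^{2/3}$. Therefore $|C_I|\ge n-2n^{2/3}/\kappa$.

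Each column $U^Iz$ of $X$ now agrees with $D$ on more than $r$ rows of $C_I$. Applying $(*)$ to $Uz$ gives $X=U^I\Sigma V^*$. Applying $(*)$ to the rows gives $X=L_0$, which proves (4).

Greedily choose a maximal family of distinct kept matrices whose sets $A(X)$ meet pairwise in fewer than $r$ rows. By (4), this family contains $L_0$. It has at most $1/\kappa$ members, because $k=\lfloor1/\kappa\rfloor+1$ such sets would cover $k\kappa n-o(n)>n$ rows.

*Small ranks.* Let $r\le(\log n)^{1/3}$. Try each of $\lfloor n/(2r+2)\rfloor$ disjoint diagonal blocks $I\times I$ with $|I|=r+1$ and $I\subset[1,n/2]$. Let $J'$ consist of the first $\lceil\log^2n\rceil$ indices $j\in(n/2,n)$ for which $D_{I,j}$ is a nonzero vector in $\operatorname{range}D_{I,I}$. Record $J'$ and the row space of $D_{I,J'}$.

Since $\kappa^{(r+1)^2}=n^{-o(1)}$, w.h.p. some block is entirely clean. For the first such block, $(*)$ shows that the test selects exactly the columns that are clean on $I$. There are $n^{1-o(1)}$ of these. Thus $J'$ is determined by $\Lambda$ and is admissible, and the recorded space is $\operatorname{range}V_{J'}$. ∎

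### Proof of Lemma 2

Let $W_1$ consist of the left singular vectors of $[N_{11}\ N_{12}]$ with singular values above $\delta^2\sigma$. Define $W_2$ in the same way from $[N_{11}^*\ N_{21}^*]$. Each has at most $2m^2\ell^2/(\delta^2\sigma)^2=2r\ell^{122}$ columns.

*(a)* Let $P^+$ project onto $\operatorname{range}[U_1\ W_1]$. By (3), $\|(I-P^+)F_{11}\|\le2\delta^2\sigma$, so $\|(I-P^+)P\|\le2\delta$. The same holds on the right.

*(b)* Put $\tilde V=(I-W_2W_2^*)V_1$ and $B=\kappa^{-1}\tilde V(\tilde V^*\tilde V)^{-1}\Sigma^{-1}$. By (F1), $\|B\|\le C\sqrt m/\sigma$. Since $\kappa L_{a1}B=U_a$, equation (3) gives
$$\|F_{a1}B-U_a\|\le C\delta^2\sqrt m,\qquad a=1,2.\tag{5}$$
Hence
$$\|(I-P)U_1\|\le\delta\sigma\|B\|+C\delta^2\sqrt m\le C\delta\sqrt m.$$
The same bound holds for $(I-Q)V_1$, and $\|\Sigma\|_F=1$ gives (b).

*(c)* Condition on the unswapped data and on the column swaps. The matrix
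$$S=F_{11}^*F_{11}+F_{21}^*F_{21}+\delta^2\sigma^2I$$
is then fixed. The matrix $S^{-1/2}(F_{21}^*F_{21}-F_{11}^*F_{11})S^{-1/2}$ is a Rademacher series in the row swaps, with variance parameter at most $2m\ell^2/(\delta\sigma)^2\le\ell^{-100}$. By matrix Khintchine, its norm is w.h.p. at most $1/2$. Thus
$$F_{21}^*F_{21}\preceq3F_{11}^*F_{11}+\delta^2\sigma^2I.$$
It follows that $\|\Phi\|\le2$ and $\|F_{21}(I-Q)\|\le2\delta\sigma$. As $\Phi F_{11}=F_{21}Q$, (5) yields $\|\Phi U_1-U_2\|\le C\delta\sqrt m$. Symmetrically, $\|\Psi\|\le2$ and $\|\Psi V_1-V_2\|\le C\delta\sqrt m$. These bounds give (c). ∎

### Proof of Lemma 3

Condition on the swaps. Put $\hat U=[U_1\ \sqrt mW_1]$ and $\hat V=[V_1\ \sqrt mW_2]$, with rows $\hat u_i$ and $\hat v_j$. Each matrix has at most $k=3r\ell^{122}$ columns, and $k/m\le C\ell^{-128}$.

Elements of $\mathcal V^+$ have the form $X(A)=\hat UA\hat V^*$. Let $A_{11}$ be the leading $r\times r$ block of $A$. W.h.p. both $\hat U^*\hat U/m$ and $\hat V^*\hat V/m$ are within $C\sqrt{k/m}$ of the identity. Consequently
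$$\|X(A)\|_{\rm av}=(1+O(\ell^{-64}))\|A\|_F,\qquad\langle L,X(A)\rangle=\operatorname{tr}(\Sigma A_{11})+O(\ell^{-64}\|A\|_F).\tag{6}$$

*A uniform law of large numbers.* Let $\phi_{ij}:\mathbb R^2\to[-1,1]$ be fixed $2$-Lipschitz functions, and put $f(A)=m^{-2}\sum_{i,j}\phi_{ij}(L_{ij},X(A)_{ij})$. We claim that
$$\mathbb E\sup_{\|A\|_F\le3\ell}|f(A)-\mathbb Ef(A)|\le C(\ell^2k/m)^{1/3}\le C\ell^{-42}.\tag{7}$$

For $R\ge1$, define
$$\Delta_j=\sup_{\|a\|,\|b\|\le R}\Big|\frac1m\sum_i\big(\phi_{ij}(u_i^*b,\hat u_i^*a)-\mathbb E\phi_{ij}(u_i^*b,\hat u_i^*a)\big)\Big|.$$
Symmetrization and the vector contraction inequality [21] reduce its expectation to Rademacher averages of the linear forms $u_i^*b$ and $\hat u_i^*a$. This gives $\mathbb E\Delta_j\le CR\sqrt{k/m}$.

Column $j$ of $f(A)$ corresponds to $b=\Sigma v_j$ and $a=A\hat v_j$. For every $A$ in (7), the fraction of columns for which either vector has norm above $R$ is at most $10\ell^2\|\hat V\|^2/(mR^2)$. Therefore
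$$\mathbb E\sup_A|f-\mathbb E_{U_1}f|\le CR\sqrt{k/m}+C\ell^2/R^2.$$
The same holds with $V_1$ in place of $U_1$. By Jensen's inequality, that bound also controls $\mathbb E\sup_A|\mathbb E_{U_1}f-\mathbb Ef|$. Optimizing over $R$ proves (7).

*Integration by parts.* Fix $A$ and an entry $(i,j)$. The gradient $g$ of $X_{ij}$ in $u_i$ is affine in $v_j$. It satisfies $\mathbb Ev_j^*\Sigma g=\operatorname{tr}(\Sigma A_{11})$ and $\mathbb E\|g\|^2\le\mathbb EX_{ij}^2$. Gaussian integration by parts in $u_i$, followed by (F4), gives
$$\mathbb E[L_{ij}e^{\mathrm iX_{ij}}]=\mathrm i\,\mathbb E[v_j^*\Sigma g\,e^{\mathrm iX_{ij}}]=\mathrm i\operatorname{tr}(\Sigma A_{11})\,\mathbb Ee^{\mathrm iX_{ij}}+O\Big(\sqrt{\mathbb EX_{ij}^2/r}\Big).$$

Let $w$ be either the all-ones matrix or $\cos M_{11}$. Multiply by $w_{ij}$ and average, noting that $\mathbb E\|X(A)\|_{\rm av}^2=\|A\|_F^2$. Then apply (7) to the real and imaginary parts of $w_{ij}e^{\mathrm iy}$ and $w_{ij}\bar xe^{\mathrm iy}/\ell$, where $\bar x$ is $x$ clipped to $[-\ell,\ell]$. Clipping changes the expectations by $O(e^{-c\ell})$.

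By (6) and Markov's inequality, w.h.p. all $X\in\mathcal V^+$ with $\|X\|_{\rm av}\le2\ell$ satisfy
$$\operatorname{av}[w\circ L\circ e^{\mathrm iX}]-\mathrm i\langle L,X\rangle\operatorname{av}[w\circ e^{\mathrm iX}]=O(\delta).\tag{8}$$

Take $X,X'\in\mathcal V^+$ with norms at most $\ell$ and $1$. Evaluated at $X+tX'$ for $0\le t\le1$, the left side of (8) is $O(\delta)$, and its second derivative in $t$ is $O(\ell)$. Its first derivative at zero is therefore $O(\sqrt{\ell\delta})$. That is,
$$\operatorname{av}[w\circ L\circ X'\circ e^{\mathrm iX}]=\langle L,X'\rangle\operatorname{av}[w\circ e^{\mathrm iX}]+\mathrm i\langle L,X\rangle\operatorname{av}[w\circ X'\circ e^{\mathrm iX}]+O(\ell^{-14}).\tag{9}$$
With $w=1$, this is (a) on $\mathcal V^+$.

*Part (b) on $\mathcal V^+$.* Write $\approx$ for equality up to $O(\ell^{-14})$. Taking $X=0$ and $w=\cos M_{11}$ in (9) gives
$$\langle L\circ\cos M_{11},X'\rangle\approx\operatorname{av}[\cos M_{11}]\,\langle L,X'\rangle.$$

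Let $f_0(t)=\operatorname{av}[e^{\mathrm itL}]$ and $f_1(t)=\operatorname{av}[X'\circ e^{\mathrm itL}]$. Equations (8) and (9) with $X=tL$ give $f_0'\approx-tf_0$ and $f_1'\approx\mathrm i\langle L,X'\rangle f_0-tf_1$ on $[0,1]$. Hence
$$f_0\approx e^{-t^2/2},\qquad f_1\approx\big(\operatorname{av}[X']+\mathrm it\langle L,X'\rangle\big)e^{-t^2/2}.$$
In particular $\operatorname{av}[\cos L]\approx e^{-1/2}$. The real part of (9) at $X=L$ then gives $\langle L\circ\cos L,X'\rangle\approx0$. This proves (b) with $G$ replaced by
$$G^0=\tfrac12(1+\kappa\cos L+\rho\cos M_{11}).$$

Given $U,V$, the entries of $G-G^0$ are independent, centered and bounded. On the event $\max|L_{ij}|\le\ell$, the conditional expectation of $\|\mathcal P_{\mathcal V^+}((G-G^0)\circ L)\|_{\rm av}^2$ is at most $\ell^2k^2/m^2$. Also $\operatorname{av}[G-G^0]=O(\ell/m)$ w.h.p. So (b) holds on $\mathcal V^+$.

Finally, the expressions in (a) and (b) are $C\ell$-Lipschitz in $X$ and $X'$. By Lemma 2(a), passing from $\mathcal V^+$ to $\mathcal V$ costs only $O(\delta\ell^2)$. ∎

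### Proof of Lemma 4

Write $\mathcal A=\mathcal A_{h-G}$ and $\Theta=\sum_k\lambda_k\langle X_k,\cdot\rangle X_k$, with $\lambda_k>0$ and orthonormal $X_k\in\mathcal V$. Put $p=\sum_k\lambda_kX_k\circ X_k$, so that $\operatorname{av}[p]=\operatorname{tr}\Theta$.

W.h.p. $\operatorname{av}[G]>0$. The entropy has infinite slope at zero, so the optimal $h$ is positive. The optimality condition for (2) is then
$$h=\beta e^{-p}\qquad\text{for a scalar }\beta>0.$$
Since $\operatorname{av}[h-G]=0$ and $0\le G\le1$,
$$\eta\operatorname{tr}\Theta\le\operatorname{tr}(\Theta\mathcal A)=\langle p,h-G\rangle=\langle-\log h,\,h-G\rangle\le1/e.$$
For the last step, entries with $h\ge1$ contribute at most zero, and the others contribute at most $-h\log h$. Thus $\operatorname{tr}\Theta\le4/\kappa$, which gives the bound on $\dim\mathcal E$. By Jensen's inequality, $h\le\beta\le e^{\operatorname{tr}\Theta}\le C$.

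Let $L=L_{11}$ and $X=\sum_k\sqrt{2\lambda_k}\,\gamma_kX_k$, with fresh standard Gaussians $\gamma_k$. Then
$$\mathbb E_\gamma e^{\mathrm iX}=e^{-p},\qquad\mathbb E_\gamma\big[\mathrm i\langle L,X\rangle e^{\mathrm iX}\big]=-2(\Theta L)\circ e^{-p}.$$
Average Lemma 3(a) over $\gamma$ and multiply by $\beta$. The event $\|X\|_{\rm av}>\ell$ contributes $O(e^{-c\ell^2})$.

Put $\theta=L/\|L\|_{\rm av}$. Using Lemma 2(b) and Lemma 3(b), we obtain the following identities, with errors of norm $O(\ell^{-14})$:
$$\mathcal A_h\theta\approx\operatorname{av}[G]\,\theta-2\mathcal A_h\Theta\theta,\qquad\mathcal A_G\theta\approx(\operatorname{av}[G]-c_0)\,\theta.\tag{10}$$
Write $\Theta\theta=a\theta+\xi$, with $a\ge0$ and $\xi\perp\theta$. The first identity becomes
$$(1+2a)\mathcal A_h\theta\approx\operatorname{av}[G]\,\theta-2\mathcal A_h\xi.\tag{11}$$
Pair (11) and the second identity in (10) with $\xi$. Because $\mathcal A_h\succeq0$, we find $\langle\mathcal A\theta,\xi\rangle\le C\ell^{-14}$.

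Let the real random variable $t$ follow the spectral measure of $\mathcal A$ at $\theta$. The function $(t-\eta)_+$ is nondecreasing and $1$-Lipschitz, so
$$\langle\mathcal A\theta,\xi\rangle=\operatorname{Cov}\big(t,(t-\eta)_+\big)\ge\operatorname{Var}\big((t-\eta)_+\big)=\|\xi\|_{\rm av}^2.$$
Hence $\|\xi\|_{\rm av}\le C\ell^{-7}$.

Pairing (11) with $\theta$ gives $\langle\mathcal A_h\theta,\theta\rangle\ge\operatorname{av}[G]-2a-o(1)$. Therefore
$$a\ge\langle\mathcal A\theta,\theta\rangle-\eta\ge c_0-\eta-2a-o(1).$$
Since $c_0>0.3\kappa$, we get $a\ge\kappa/16$ for large $n$. Finally,
$$\|\theta-\mathcal P_{\mathcal E}\theta\|_{\rm av}\le\frac{\|\xi\|_{\rm av}}{a-\kappa/20}\le C\ell^{-7}.\qquad∎$$

### Proof of Lemma 5

Choose the net point closest to $L_{11}$. Capping singular values is the Frobenius projection onto a convex set that w.h.p. contains $L_{11}$. So $\|Y-L_{11}\|_{\rm av}\le2\varepsilon$.

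The matrix $K=F^+YF^+$ depends only on the swaps, $U_1$, $V_1$ and $\Lambda_{11}$. It satisfies
$$\|K\|\le\frac{C}{\delta^2\sigma},\qquad\|K\|_F\le\frac{m}{\delta^2\sigma^2}.$$

Below, $L=L_{22}$, and $i,j$ index block $22$. W.h.p. no clean entry is clipped. We may therefore analyze $\hat Y_{ij}=s\,a_i^*Kb_j$, where
$$a_i=\Lambda_iV_1\Sigma u_i+n_i,\qquad b_j=\Lambda_j'U_1\Sigma v_j+n_j'.$$
Here $\Lambda_i$ and $\Lambda_j'$ are the diagonal masks of row $i$ of block $21$ and column $j$ of block $12$. The vectors $n_i,n_j'$ hold the clipped occluding values.

Put $H=\hat Y-L$. Each $H_{ij}$ is affine in $u_i$. Its gradient, and its covariance with $L_{ij}$ over $u_i$, are
$$g_{ij}=s\Sigma V_1^*\Lambda_iKb_j-\Sigma v_j,\qquad c_{ij}=g_{ij}^*\Sigma v_j.$$

*Choice of $s$.* Let $\mathbb E'$ denote expectation over $U_2,V_2$ only. Then
$$\mathbb E'c_{ij}=\mathbb E'[H_{ij}L_{ij}]=st_{ij}-1,\qquad t_{ij}=\operatorname{tr}(\Lambda_iK\Lambda_j'U_1\Sigma^3V_1^*).$$
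The number $t_{ij}$ is a bilinear form in two independent masks, with coefficient matrix $K^*\circ(U_1\Sigma^3V_1^*)$. Its mean $\bar t$ over these masks does not depend on $(i,j)$.

The entries of $U_1\Sigma^3V_1^*$ are w.h.p. $O(\ell/r)$. So the variance of $t_{ij}$ is at most $Cm(\ell/r)^2\|K\|_F^2\le C\ell^{122}/m$. By (1) and Markov's inequality, w.h.p.
$$\operatorname{av}[(t_{ij}-\bar t)^2]\le\varepsilon^2/r.\tag{12}$$

For $s=1$, Lemma 2(c) gives $\|H\|_{\rm av}\le C\varepsilon$ w.h.p. Now $\|H\|_{\rm av}^2$ is a nonnegative polynomial of degree at most four in $(U_2,V_2)$. By hypercontractivity and the Paley–Zygmund inequality, it is at least half its mean with probability bounded below by a constant. Hence w.h.p. $\mathbb E'\|H\|_{\rm av}^2\le C\varepsilon^2$. Cauchy–Schwarz and (12) then give $|\bar t-1|\le C\varepsilon$.

Choose the grid value $s$ closest to $1/\bar t$. The bound $\mathbb E'\|H\|_{\rm av}^2\le C\varepsilon^2$ persists. By (12) and (F4), we now also have $\mathbb E'\operatorname{av}[c_{ij}^2]\le C\varepsilon^2/r$.

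From here on, condition on everything except $U_2$. By Markov's inequality and the bound on $\|K\|$, w.h.p.
$$\operatorname{av}[\|g_{ij}\|^2]\le\mathbb E\|H\|_{\rm av}^2\le\ell\varepsilon^2,\qquad\operatorname{av}[c_{ij}^2]\le\frac{\ell\varepsilon^2}{r},\qquad\max_{i,j}\|g_{ij}\|\le C\ell^{61}.\tag{13}$$

On block $22$, decompose
$$\kappa(Z-L)=(\Lambda-\kappa)\circ L+A+B,$$
$$A=\Lambda\circ(\cos(\ell H)-1)\circ L,\qquad B=\Omega\circ\bar M\circ\cos\big(\ell(M-\hat Y)\big).$$
The first term has norm $O(\ell\sqrt m)$ w.h.p., as in (3). Under our conditioning, each of $A$ and $B$ has independent rows.

*Clean entries.* Fix a unit vector $y$ and a row $i$. Put $\alpha_j=\Lambda_{ij}(\cos(\ell H_{ij})-1)$. Then
$$(Ay)_i=u_i^*\varphi(u_i),\qquad\varphi=\Sigma V_2^*(\alpha\circ y).$$
We have $|\alpha_j|\le\min(2,\ell|H_{ij}|)$, and $\nabla\alpha_j$ is $g_{ij}$ times a scalar bounded by $\ell$. With $d_j=\|g_{ij}\|$, this gives
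$$(\operatorname{div}\varphi)^2\le\ell^2\sum_jc_{ij}^2,\qquad\|\varphi\|^2\le\frac Cr\|\operatorname{diag}(\alpha)V_2\|^2,\qquad\|\nabla\varphi\|_F^2\le\frac{C\ell^2}r\|\operatorname{diag}(d)V_2\|^2.$$
Apply (F3) and (F1), sum over $i$, and use (13):
$$\mathbb E\|Ay\|^2\le C\ell^4\varepsilon^2\sigma^2+Cm\ell^{124}\le C\ell^{-6}\sigma^2.$$
Since $\mathbb E\max_i\|A_i\|^2\le Cm$, (F2) yields $\mathbb E\|A\|^2\le C\ell^{-6}\sigma^2$.

*Occluded entries.* By (13), the entries of $B$ with $|c_{ij}|>1/4$ have total Frobenius norm at most $4\ell^{3/2}\varepsilon\sigma$. Set them to zero and call the result $B'$.

The gradient of $\hat Y_{ij}$ in $u_i$ is $\hat g_{ij}=g_{ij}+\Sigma v_j$. For $j'\ne j$, the vector $\hat g_{ij'}$ does not involve $v_j$. Thus, w.h.p. over $V_2$, all triples $(i,j,j')$ with $j\ne j'$ satisfy
$$|\hat g_{ij'}^*\Sigma v_j|\le C\ell^{62}/\sqrt r=o(1).$$
Testing against $\Sigma v_j$ shows that $\|\hat g_{ij}\pm\hat g_{ij'}\|\ge1/2$ whenever $|c_{ij}|\le1/4$.

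The product formula for cosines and the Gaussian characteristic function now give
$$|\mathbb EB'_{ij}B'_{ij'}|\le\ell^2e^{-\ell^2/8}\qquad(j\ne j').$$
Hence $\|\mathbb EB'^*B'\|\le Cm\ell^2$, and (F2) yields $\mathbb E\|B'\|^2\le Cm\ell^3$.

By (1) and Markov's inequality, each term in the decomposition is w.h.p. $o(\ell^{-2}\sigma)$. ∎

### Proof of Lemma 6

All matrices here refer to block $22$. Let $P_0,Q_0$ project onto the column and row spaces of $L$, and let $T=\{P_0X+X'Q_0\}$ be its tangent space. Define $\hat P,\hat Q,\hat T$ in the same way from the leading $r$ singular vectors of $Z$.

W.h.p. $\sigma_r(L)\ge c\sigma$. The projectors $\hat P,\hat Q,\mathcal P_{\hat T}$ are therefore within $C\ell^{-2}$ of $P_0,Q_0,\mathcal P_T$.

The diagonal entries of $P_0$ and $Q_0$ are w.h.p. $O(r/m)$. For such a matrix and an independent Bernoulli set $\Lambda$ of density $\kappa$, the following hold w.h.p.:

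- $\|\mathcal P_T-\kappa^{-1}\mathcal P_T\mathcal P_\Lambda\mathcal P_T\|\le C\sqrt{r\ell/m}$ [22, Thm. 4.1].
- If $\kappa\ge Cr\ell^2/m$, then $L$ is the unique matrix of least nuclear norm with the given entries on $\Lambda$ [23, Thm. 1].

By the second fact, it suffices to identify $\Lambda$.

*An approximate mask.* Since $Q_0$ is uniformly distributed and $r\ge m^{1/4}$, concentration shows that w.h.p. every row of $NQ_0$ and $EQ_0$ in (3) has norm $O(\ell\sqrt r)$. Every row of $F(\hat Q-Q_0)$ has norm $O(\sqrt m/\ell)$. So each row of $F\hat Q/\kappa$ is within $\sqrt{m/\ell}$ of the corresponding row of $L$. The same holds for the columns of $\hat PF/\kappa$.

Find any $\tilde L$ whose rows are within $\sqrt{m/\ell}$ of those of $F\hat Q/\kappa$, and whose columns are within $\sqrt{m/\ell}$ of those of $\hat PF/\kappa$. This is a feasible convex problem. Put $w=\ell^{-1/3}$ and $\Lambda'=\{|D-\tilde L|\le w\}$. Then
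$$\Lambda\triangle\Lambda'\subset\{|\tilde L-L|>w\}\cup\{|M-L|\le2w\}.$$
The first set has at most $4wm$ entries in each row and column. By Gaussian anti-concentration and Chernoff's bound, the second has w.h.p. at most $Cwm$.

Call a matrix *sparse* if it has at most $m\ell^{-1/4}$ nonzero entries in each row and column. Then $\Lambda\triangle\Lambda'$ is sparse. If $\Gamma$ is the union of two sparse supports, (F1) and the decomposition $X=P_0X+(I-P_0)XQ_0$ give
$$\|\mathcal P_\Gamma X\|_F=o(1)\|X\|_F\qquad\text{for all }X\in T.\tag{14}$$

*The iteration.* Define $\Pi(X)$ by projecting $X$, in Frobenius norm, onto $\{X':\|X'-Z\|\le\ell^{-2}\sigma\}$ and then truncating to rank $r$. This ball contains $L$, so
$$\|\Pi(X)-L\|_F\le2\|X-L\|_F,\qquad\|\Pi(X)-L\|\le4\ell^{-2}\sigma.$$

Start from $X_0=\Pi(Z)$. Let $R_t=\mathcal P_{\Lambda'}(D-X_t)$, and let $S_t$ be a closest sparse matrix to $R_t$. Its support is a maximum-weight bipartite subgraph with bounded degrees, which is found by linear programming. Set
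$$X_{t+1}=\Pi\big(X_t+\kappa^{-1}\mathcal P_{\hat T}(R_t-S_t)\big).$$

Let $H=L-X_t$. Since $X_t$ has rank at most $r$, the Schur complement formula gives
$$\|\mathcal P_{T^\perp}H\|_F\le\frac{\|H\|\,\|H\|_F}{\sigma_r(L)-\|H\|}=o(1)\|H\|_F.$$
Moreover $R_t=\mathcal P_\Lambda H+S^0$, where $S^0$ is supported on $\Lambda\triangle\Lambda'$. Let $\Gamma$ be the union of the supports of $S_t$ and $S^0$. The optimality of $S_t$ and (14) imply
$$\|S_t-S^0\|_F\le2\|\mathcal P_\Gamma H\|_F=o(1)\|H\|_F.$$
Combining these estimates with the first cited fact,
$$\|X_{t+1}-L\|_F\le2\|H-\kappa^{-1}\mathcal P_{\hat T}\mathcal P_\Lambda H\|_F+2\kappa^{-1}\|S_t-S^0\|_F\le\tfrac12\|H\|_F$$
for large $n$.

After $C\ell$ iterations, $\|X_t-L\|_F\le m^{-4}$. W.h.p. every entry satisfies $|M_{ij}-L_{ij}|>2m^{-4}$. Therefore $\Lambda=\{|D-X_t|\le m^{-4}\}$ exactly. ∎
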